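\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\Capa}{cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}

\title{The sharp inequality between capacity and polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{31B15 (49Q10, 35J08)}
\keywords{Capacity, polarization tensor, ellipsoids, stability estimates, Robin function}

\begin{document}

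\begin{abstract}
We prove that, among all conductors in $\R^N$ with a given polarization tensor, the ellipsoid has the largest capacity. We also prove that the ball has the least mean polarization among conductors of given capacity, as conjectured by Schiffer and Szeg\H{o} (Trans.\ Amer.\ Math.\ Soc.\ '49). We determine the equality cases and obtain stability of the ball with the optimal exponent. After an inversion, the result extends Suita's inequality for the Robin function from the plane to every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $K\subset\R^N$, $N\ge3$, be compact. Its \emph{capacity} is
\[
\Capa(K)=\inf\Big\{\int_{\R^N}|\nabla v|^2:\ v\in C_c^\infty(\R^N),\ v=1\text{ near }K\Big\},
\]
and its \emph{polarization tensor} is the symmetric matrix $M(K)$ given by
\[
M(K)e\cdot e=\inf\Big\{\int_{\R^N}|\nabla v|^2:\ v\in C_c^\infty(\R^N),\ c\in\R,\ v=x\cdot e+c\text{ near }K\Big\}.
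\]
The first is the charge of the conductor $K$ at unit potential. The second gives the dipole moment that the uncharged conductor acquires in a uniform field, all components of $K$ being kept at the same potential. We write $\omega_N=|B_1|$ and denote by $r(K)$ the radius of a ball with the same capacity as $K$. For balls,
\[
\Capa(\overline{B}_r)=N(N-2)\omega_Nr^{N-2},\qquad M(\overline{B}_r)=N\omega_Nr^N\,\Id .
\]

The \emph{isocapacitary inequality} states that $|K|\le\omega_Nr(K)^N$. Its stability is measured by the following quantity.

\begin{defin}
The Fraenkel asymmetry of a set $\Omega$ with $0<|\Omega|<\infty$ is
\[
\mathcal A(\Omega)=\inf\big\{|\Omega\Delta B|/|B|:\ B\text{ a ball},\ |B|=|\Omega|\big\}.
\]
\end{defin}

De Philippis, Marini and Mukoseeva \cite{DMM} proved that
\begin{equation}\label{e:dmm}
\omega_Nr(K)^N\ge|K|\big(1+c(N)\mathcal A(K)^2\big).
\end{equation}
They state this for open sets, and it passes to compact sets by outer approximation. See \cite{GMR,GNR,WL} for recent effective and fractional stability results.

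The isocapacitary inequality is the first half of a chain proposed in the early work on electrostatic isoperimetric problems \cite{SS,PS}. The second half bounds the capacity from above.

\begin{conj}[Schiffer and Szeg\H{o} \cite{SS}, see also \cite{Her}]\label{c:ss}
For every conductor $K\subset\R^3$,
\[
\tfrac13\tr M(K)\ge4\pi\,r(K)^3 .
\]
\end{conj}

In the classical notation this reads $P_m+V\ge4\pi C^3$. It was tested on special shapes in \cite{SS,Her}, and we are not aware of a proof even for convex bodies. There is little room in it: for the cube, the known numerical values of the two sides differ by less than one percent.

The weaker inequality $\frac13\tr M(K)\ge3|K|$, in which capacity is replaced by volume, was proved by Schiffer \cite{Sch}. It has an anisotropic refinement of Hashin--Shtrikman type. If $M(K)$ is positive definite, there is exactly one centered ellipsoid $E_K$ with $M(E_K)=M(K)$, the \emph{equivalent ellipsoid} (Lemma \ref{l:equiv}). For perfect conductors the refinement takes the following form.

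\begin{theorem}[\cite{Lip,CV}]\label{t:hs}
If $|K|>0$, then $|K|\le|E_K|$.
\end{theorem}

The equality case of these volume bounds was settled by Kang and Milton \cite{KM}. They give no information on $\Capa(K)$, which is already positive for a plate of zero volume.

In this paper we prove Conjecture \ref{c:ss} in every dimension, and we show that Theorem \ref{t:hs} holds with capacity in place of volume.

\subsection{Main result}
Ellipsoids are always closed, solid and nondegenerate. We denote by $\widehat K$ the union of $K$ with the bounded components of its complement.

\begin{theorem}\label{t:main}
Let $N\ge3$ and let $K\subset\R^N$ be a compact set of positive capacity.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item If $E$ is an ellipsoid with $M(K)\le M(E)$, then
\[
\Capa(K)\le\Capa(E).
\]
Equality holds if and only if $\widehat K$ is a translate of $E$, up to a set of zero capacity.
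\item One has
\[
\tr M(K)\ge N^2\omega_N\,r(K)^N .
\]
Equality holds if and only if $\widehat K$ is a ball, up to a set of zero capacity.
\end{enumerate}
\end{theorem}

No regularity, convexity or connectedness is assumed. Both parts come from a single family of linear inequalities for $M(K)$, one for each ellipsoid (Proposition \ref{p:main}). That family also gives the sharp inequality for plates (Remark \ref{r:plates}).

We next consider stability. Define the deficit
\[
D(K)=\frac{\tr M(K)}{N^2\omega_Nr(K)^N}-1 .
\]
It cannot control $\mathcal A(K)$: a thin spherical shell with a small hole has small deficit and asymmetry close to $2$. It does control the asymmetry of every equipotential.

\begin{theorem}\label{t:stab}
Let $K$ be as in Theorem \ref{t:main}, with capacitary potential $u$.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item For every $t\in(0,1)$ there is $c(N,t)>0$ such that
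\[
D(K)\ge c(N,t)\,\mathcal A(\{u>t\})^2 .
\]
\item If $|K|>0$, then $\tr M(K)\ge N^2|K|\big(1+c(N)\mathcal A(K)^2\big)$.
\end{enumerate}
In both inequalities the exponent $2$ is optimal.
\end{theorem}

Part (B) is the sharp quantitative form of Schiffer's inequality. It follows at once from Theorem \ref{t:main} and \eqref{e:dmm}.

Conjecture \ref{c:ss} also has a conformally invariant meaning. Let $\Omega\subset\R^N$ be a domain whose complement has positive capacity, and write its Green function, suitably normalized, as $|x-y|^{2-N}-H(x,y)$. The function $H(x,x)$ is the \emph{Robin function}, and $\varrho(x)=H(x,x)^{-1/(N-2)}$ is the \emph{harmonic radius} of $\Omega$; see \cite{BF}.

\begin{theorem}\label{t:robin}
The harmonic radius satisfies
\begin{equation}\label{e:suita}
N|\nabla\varrho|^2-2\varrho\,\Delta\varrho\ge4N\qquad\text{in }\Omega .
\end{equation}
Equality at one point forces $\Omega$ to be a ball, a half-space or the exterior of a ball, up to a set of zero capacity. Moreover $H(x,x)^{1/2}\le v_\Omega(x)$, where $v_\Omega$ is the maximal solution in $\Omega$ of the Loewner--Nirenberg equation $\Delta v=N(N-2)v^{\frac{N+2}{N-2}}$.
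\end{theorem}

Inequality \eqref{e:suita} says that the metric $4\varrho^{-2}|dx|^2$ has scalar curvature at most $-N(N-1)$. For $N=2$, with the logarithmic Green function, it is Suita's conjecture \cite{Sui}. That conjecture was proved by B\l ocki \cite{Blo}, and its equality case by Guan and Zhou \cite{GZ}. Their proofs use $L^2$ estimates for the $\bar\partial$ operator.

\subsection{Strategy of the proof and structure of the paper}
Schwarz symmetrization bounds capacity from below, so it cannot give Theorem \ref{t:main}. We use instead a divergence identity which couples the charged conductor with the conductor in a uniform field.

Fix an ellipsoid $E$ with the same capacity as $K$. The capacitary potential of $E$ is a function of the confocal parameter $\lambda$, and its potentials in uniform fields have the form $x_if_i(\lambda)$. For $K$, we \emph{define} a function $\lambda$ and a vector field $Y$ by requiring the same formulas to hold with $Y_i$ in place of $x_i$. We then construct a vector field, quadratic in $Y$, with three properties. It vanishes on $\partial K$, its flux at infinity is a weighted trace of $M(K)-M(E)$, and its divergence is a sum of squares.

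The construction adds $2\times2$ minors of $\nabla Y$ to the energy, as in the translation method of Murat and Tartar and of Lurie and Cherkaev \cite{Tar,LC}. Here the coefficients of the minors depend on the capacitary potential and solve a system of ordinary differential equations. The idea of choosing weights along the level sets of a Green function in this way comes from \cite{Blo,GZ}.

Section \ref{s:pot} collects the preliminaries. The identity is established in Section \ref{s:id}, and Theorem \ref{t:main} is proved in Section \ref{s:main}. For stability we follow the order of \cite{DMM}: Section \ref{s:bdd} treats sets of bounded diameter, and Section \ref{s:red} removes this restriction. Theorems \ref{t:stab} and \ref{t:robin} are proved in Section \ref{s:end}.

\section{Potentials and ellipsoids}\label{s:pot}

\subsection{Potentials}
Let $D^{1,2}$ be the completion of $C_c^\infty(\R^N)$ in the norm $\|\nabla v\|_{L^2}$. Let $\mathcal H_K$ be the closure in $D^{1,2}$ of the test functions vanishing near $K$. For $\varphi$ smooth near $K$, we denote by $h_K[\varphi]$ the orthogonal projection onto $\mathcal H_K^\perp$ of any test function equal to $\varphi$ near $K$. This is the function of least energy which equals $\varphi$ quasi-everywhere on $K$. It is harmonic outside $K$, depends linearly on $\varphi$, and obeys the maximum principle.

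The distribution $-\Delta h_K[\varphi]$ is supported in $K$, and its value on $\psi$ is $\int\nabla h_K[\varphi]\cdot\nabla h_K[\psi]$. Hence, with $\kappa_N=N(N-2)\omega_N$,
\begin{equation}\label{e:rep}
h_K[\varphi](x)=\frac1{\kappa_N}\int_{\R^N}\nabla h_K[\varphi]\cdot\nabla h_K\big[|x-\cdot|^{2-N}\big],\qquad x\notin K .
\end{equation}

Suppose $\Capa(K)>0$. The capacitary potential is $u=h_K[1]$, and we always use its superharmonic representative. Let $x_K$ be the barycenter of the positive measure $-\Delta u$, and put $w_i=h_K[(x-x_K)_i]$. Then
\[
\int\nabla w_i\cdot\nabla u=0,\qquad M_{ij}(K)=\int\nabla w_i\cdot\nabla w_j .
\]
Expanding the kernel in \eqref{e:rep}, we find as $|x|\to\infty$
\begin{equation}\label{e:asym}
u=\frac{r(K)^{N-2}}{|x|^{N-2}}+O(|x|^{1-N}),\qquad
w=\frac{M(K)x}{N\omega_N|x|^N}+O(|x|^{-N}).
\end{equation}
These expansions may be differentiated.

Affine functions are harmonic, so $u$ and $w$ do not change when $K$ is replaced by $\widehat K$. We call $K$ \emph{regular} if it is the closure of a bounded smooth open set and its complement is connected. Every $\widehat K$ is the intersection of a decreasing sequence of regular sets $K_k$. The spaces $\mathcal H_{K_k}$ increase and their union is dense in $\mathcal H_{\widehat K}$. Therefore the potentials of $K_k$ converge to those of $K$ in $D^{1,2}$, and locally smoothly outside $\widehat K$. In particular $\Capa(K_k)$, $M(K_k)$ and $x_{K_k}$ converge to the corresponding quantities for $K$.

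\subsection{Ellipsoids}
Let $E=\{x:\sum_ix_i^2/a_i^2\le1\}$. For $t\ge0$ set
\[
s_i(t)=a_i^2+t,\qquad P(t)=\prod_{i=1}^Ns_i(t)^{1/2},\qquad
I_0=\int_0^\infty\frac{dt}P,\qquad I_i=\int_0^\infty\frac{dt}{s_iP}.
\]
Outside $E$, the confocal parameter $\lambda_E>0$ is defined by $\sum_ix_i^2/s_i(\lambda_E)=1$. The classical formulas for the potentials of $E$ (see \cite{Kel,SS}) are
\begin{equation}\label{e:ell}
u_E=\frac1{I_0}\int_{\lambda_E}^\infty\frac{dt}P,\qquad
w_{E,i}=\frac{x_i}{I_i}\int_{\lambda_E}^\infty\frac{dt}{s_iP}.
\end{equation}
In any dimension, their harmonicity follows from
\begin{equation}\label{e:confocal}
\nabla\lambda_E=\frac{2z}{|z|^2},\qquad
\Delta\lambda_E=\frac{P'}{P}|\nabla\lambda_E|^2,\qquad\text{where }z_i=\frac{x_i}{s_i(\lambda_E)} .
\end{equation}
Comparison with \eqref{e:asym} gives
\begin{equation}\label{e:ellM}
\Capa(E)=\frac{2N\omega_N}{I_0},\qquad M_{ij}(E)=\frac{2\omega_N}{I_i}\,\delta_{ij}.
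\end{equation}

\begin{lemma}\label{l:equiv}
Every positive definite symmetric matrix is the polarization tensor of exactly one centered ellipsoid.
\end{lemma}

\begin{proof}
Let $\mu_i$ be its eigenvalues. As a function of $y_i=a_i^2$, the integral $I_0$ is strictly convex, and $\partial I_0/\partial y_i=-I_i/2$. So $M_{ii}(E)=\mu_i$ for all $i$ exactly when $y$ is a critical point of $I_0+\omega_N\sum_iy_i/\mu_i$. This function is lower semicontinuous and coercive on $[0,\infty)^N$. Where it is finite and $y_i=0$, its derivative in $y_i$ is $-\infty$. Its minimum is therefore attained in the interior, at the only critical point.
\end{proof}

\section{The divergence identity}\label{s:id}

\subsection{The weights}
We keep $E$ fixed and define, for $\lambda\ge0$,
\[
F_i=a_i\int_0^\lambda\frac{dt}{s_iP},\qquad
m_i=\frac2{P(\lambda)}\int_0^\lambda\frac{t\,dt}{s_iP},\qquad
b_{ij}=\int_0^\lambda\frac{m_j}{s_i}\,dt,\qquad
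\beta_{ij}=\frac{b_{ij}+b_{ji}}2 .
\]
All these functions vanish at $\lambda=0$ and are positive for $\lambda>0$.

\begin{lemma}\label{l:weights}
For every $i$,
\begin{align}
a_iF_i-s_i^2\Big(\frac{Pm_i}{2s_i}\Big)'&=\frac P4\sum_km_k,\label{e:w1}\\
m_i+\sum_{j\ne i}\beta_{ij}&=F_i^2.\label{e:w2}
\end{align}
\end{lemma}

\begin{proof}
Put $J=\int_0^\lambda dt/P$. From $a_i^2+t=s_i$ we get
\begin{equation}\label{e:w3}
a_iF_i+\tfrac12Pm_i=J .
\end{equation}
From $\sum_k1/s_k=2P'/P$ and an integration by parts we get
\begin{equation}\label{e:w4}
\frac P4\sum_km_k=\int_0^\lambda\frac{tP'}{P^2}\,dt=J-\frac\lambda P .
\end{equation}
Since $(Pm_i/2)'=\lambda/(s_iP)$, the left-hand side of \eqref{e:w1} is $a_iF_i+Pm_i/2-\lambda/P$. This proves \eqref{e:w1}. Next,
\[
m_i'=\frac{2\lambda}{s_iP^2}-\frac{m_i}2\sum_k\frac1{s_k},\qquad
\sum_{j\ne i}\beta_{ij}'=\frac{m_i}2\sum_k\frac1{s_k}+\frac1{2s_i}\sum_km_k-\frac{m_i}{s_i}.
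\]
By \eqref{e:w4} and \eqref{e:w3}, the sum of these two expressions is
\[
\frac2{s_iP}\Big(J-\frac{Pm_i}2\Big)=\frac{2a_iF_i}{s_iP}=(F_i^2)' .
\]
Integrating from $0$ gives \eqref{e:w2}.
\end{proof}

Since $N\ge3$, the integral in the definition of $m_i$ converges at infinity. Thus, as $\lambda\to\infty$,
\begin{equation}\label{e:decay}
m_i=O(\lambda^{-N/2}),\qquad |m_i'|+|b_{ij}'|+|F_i'|=O(\lambda^{-N/2-1}).
\end{equation}
We set $A_i=a_i^2I_i^2$. By \eqref{e:w2},
\begin{equation}\label{e:A}
A_i=F_i(\infty)^2=\sum_{j\ne i}\beta_{ij}(\infty).
\end{equation}

\subsection{The sum of squares}
Let $K$ be compact with $\Capa(K)=\Capa(E)$, and let $U=\R^N\setminus\widehat K$. In $U$ we have $0<u<1$. Guided by \eqref{e:ell}, we define smooth functions $\lambda:U\to(0,\infty)$ and $Y:U\to\R^N$ by
\begin{equation}\label{e:defY}
u=\frac1{I_0}\int_\lambda^\infty\frac{dt}P,\qquad
(x-x_K)_i-w_i=\frac{F_i(\lambda)}{a_iI_i}\,Y_i .
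\end{equation}
From now on all weights are evaluated at $\lambda(x)$. We write
\[
p=\nabla\lambda,\quad Z_i=\frac{Y_i}{s_i},\quad G_{ij}=\partial_jY_i,\quad
\ell=\frac{Z\cdot p}2,\quad\xi_{ij}=\frac{Z_ip_j-Z_jp_i}2 .
\]
With $e_1,\dots,e_N$ the standard basis, consider the vector field
\begin{equation}\label{e:V}
V=\sum_iF_i^2Y_i\nabla Y_i-\frac12\sum_i\frac{m_i}{s_i}Y_i^2\,p
-\sum_{i\ne j}b_{ij}Y_i\big(\partial_jY_j\,e_i-\partial_iY_j\,e_j\big).
\end{equation}
Sums over $i\ne j$, or over distinct $i,j,k$, run over ordered tuples.

\begin{lemma}\label{l:id}
In $U$ one has $\dv V=q$, where
\begin{equation}\label{e:q}
\begin{aligned}
q={}&\sum_im_i(G_{ii}-\ell)^2+\sum_{i\ne j}m_i(G_{ij}-\xi_{ij})^2\\
&+\sum_{i<j}\beta_{ij}\Big[(G_{ii}-G_{jj})^2+(G_{ij}+G_{ji})^2\Big]
+\sum_{i,j,k\ \mathrm{distinct}}\Big[\beta_{ik}G_{ij}^2+\tfrac12m_k\xi_{ij}^2\Big].
\end{aligned}
\end{equation}
\end{lemma}

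\begin{proof}
Write $V=V_1+V_2+V_3$ according to \eqref{e:V}, signs included. Since $u$ is harmonic, $\dv(p/P)=0$. Consequently
\[
\Delta\big(F_i(\lambda)\big)=\frac{(PF_i')'}P|p|^2=-\frac{a_i}{s_i^2P}|p|^2 .
\]
Since $F_iY_i$ is harmonic, $\dv(F_i^2\nabla Y_i)=-F_iY_i\Delta(F_i(\lambda))$. Thus
\[
\dv V_1=\sum_{i,j}F_i^2G_{ij}^2+\frac{|p|^2}P\sum_ia_iF_iZ_i^2 .
\]
Using $\dv(p/P)=0$ once more,
\[
\dv V_2=-\frac{|p|^2}P\sum_is_i^2\Big(\frac{Pm_i}{2s_i}\Big)'Z_i^2-\sum_{i,j}m_iZ_ip_jG_{ij}.
\]
The fields $\partial_jY_j\,e_i-\partial_iY_j\,e_j$ are divergence free, and $b_{ij}'Y_i=m_jZ_i$. Hence
\[
\dv V_3=-\sum_{i\ne j}\beta_{ij}(G_{ii}G_{jj}-G_{ij}G_{ji})-\sum_{i\ne j}m_jZ_i(p_iG_{jj}-p_jG_{ji}).
\]

We add the three formulas. By \eqref{e:w1} and Lagrange's identity, the terms without $G$ give
\[
\frac14|Z|^2|p|^2\sum_km_k=\Big(\ell^2+\sum_{i<j}\xi_{ij}^2\Big)\sum_km_k .
\]
Among the terms linear in $G$, the coefficient of $G_{ii}$ is $-2m_i\ell$. For $i\ne j$, the coefficient of $G_{ij}$ is $-2m_i\xi_{ij}$. Therefore $\dv V=q_1+q_2$, where
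\begin{align*}
q_1&=\sum_iF_i^2G_{ii}^2-\sum_{i\ne j}\beta_{ij}G_{ii}G_{jj}-2\ell\sum_im_iG_{ii}+\ell^2\sum_im_i,\\
q_2&=\sum_{i\ne j}\big(F_i^2G_{ij}^2+\beta_{ij}G_{ij}G_{ji}-2m_i\xi_{ij}G_{ij}\big)+\sum_km_k\sum_{i<j}\xi_{ij}^2 .
\end{align*}
By \eqref{e:w2},
\[
q_1=\sum_im_i(G_{ii}-\ell)^2+\sum_{i<j}\beta_{ij}(G_{ii}-G_{jj})^2 .
\]
In $q_2$ we substitute
\[
F_i^2=m_i+\beta_{ij}+\sum_{k\ne i,j}\beta_{ik},\qquad
\sum_km_k\sum_{i<j}\xi_{ij}^2=\sum_{i\ne j}m_i\xi_{ij}^2+\frac12\sum_{i,j,k\ \mathrm{distinct}}m_k\xi_{ij}^2 ,
\]
and obtain the remaining terms of \eqref{e:q}.
\end{proof}

\begin{rem}\label{r:model}
For $K=E$ we have $\lambda=\lambda_E$ and $Y=x$. By \eqref{e:confocal}, $\ell=1$ and $\xi=0$, so $q=0$. The corresponding field $V_E$ vanishes on $\partial E$. It therefore has zero flux through every large sphere.
\end{rem}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\begin{prop}\label{p:main}
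Let $K$ be compact with $\Capa(K)=\Capa(E)$. Then
\begin{equation}\label{e:main}
\sum_{i=1}^NA_i\big(M_{ii}(K)-M_{ii}(E)\big)\ge\int_Uq\,dx\ge0 .
\end{equation}
If $K$ is regular, the first inequality is an identity. The left-hand side vanishes if and only if $\widehat K$ is a translate of $E$, up to a set of zero capacity.
\end{prop}

\begin{proof}
We translate $K$ so that $x_K=0$.

\medskip\noindent\textbf{Step 1: the flux at infinity.}
Since the capacities agree, \eqref{e:asym} shows that both $\lambda$ and $\lambda_E$ equal $|x|^2+O(|x|)$, with gradients $2x+O(1)$. By \eqref{e:ellM},
\[
\frac{F_i(\lambda)}{a_iI_i}=1-\frac1{I_i}\int_\lambda^\infty\frac{dt}{s_iP}
=1-\frac{M_{ii}(E)}{N\omega_N|x|^N}+O(|x|^{-N-1}).
\]
Hence $W=Y-x$ has the expansion
\begin{equation}\label{e:W}
W=\frac{(M(E)-M(K))x}{N\omega_N|x|^N}+O(|x|^{-N}),
\end{equation}
which may be differentiated.

By \eqref{e:decay}, replacing $\lambda$ by $\lambda_E$ changes $F_i^2$, $m_i$ and $b_{ij}$ by $O(|x|^{-N-1})$. These weights differ from their limits by $O(|x|^{-N})$. Substituting $Y=x+W$ in \eqref{e:V}, we obtain
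\begin{align*}
V-V_E={}&\sum_iA_i\big(x_i\nabla W_i+W_ie_i\big)\\
&-\sum_{i\ne j}b_{ij}(\infty)\Big[W_ie_i+x_i\big(\partial_jW_j\,e_i-\partial_iW_j\,e_j\big)\Big]+O(|x|^{-N}).
\end{align*}
For $i\ne j$,
\[
x_i\big(\partial_jW_j\,e_i-\partial_iW_j\,e_j\big)=W_je_j+\big[\partial_j(x_iW_j)\,e_i-\partial_i(x_iW_j)\,e_j\big],
\]
and the field in square brackets has zero flux through spheres, by Stokes' theorem. Let $\nu=x/|x|$. Using Remark \ref{r:model} and \eqref{e:A}, we find
\[
\int_{\partial B_R}V\cdot\nu=\sum_iA_i\int_{\partial B_R}\nu_i\,(x\cdot\nabla W_i-W_i)+O(R^{-1}).
\]
The leading term in \eqref{e:W} is homogeneous of degree $1-N$, and $\int_{\partial B_1}\nu_i\nu_j=\omega_N\delta_{ij}$. Thus
\begin{equation}\label{e:flux}
\lim_{R\to\infty}\int_{\partial B_R}V\cdot\nu=\sum_iA_i\big(M_{ii}(K)-M_{ii}(E)\big).
\end{equation}

\medskip\noindent\textbf{Step 2: regular sets.}
If $K$ is regular, then $u$ and $w$ are smooth up to $\partial U$. By Hopf's lemma, $\lambda$ is a smooth defining function for $\partial U$. Now $x_i-w_i$ vanishes on $\partial U$, and $F_i(\lambda)/\lambda$ is smooth and positive on $[0,\infty)$. So $Y$ is smooth up to $\partial U$, and $V=0$ there. Lemma \ref{l:id}, \eqref{e:flux} and the divergence theorem give the asserted identity.

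\medskip\noindent\textbf{Step 3: general sets.}
Let $K_k$ be regular sets decreasing to $\widehat K$, and dilate them by factors tending to $1$ so that they have capacity $\Capa(E)$. Their polarization tensors converge to $M(K)$. The corresponding functions $q_k\ge0$ converge to $q$ locally uniformly in $U$. Step 2 and Fatou's lemma give \eqref{e:main}.

\medskip\noindent\textbf{Step 4: equality.}
Suppose that the left-hand side of \eqref{e:main} is zero. Then $q=0$ in $U$. All the weights are positive and $N\ge3$, so \eqref{e:q} gives $G=\ell\,\Id$ and $\xi=0$. For $i\ne j$ we have $\partial_j\ell=\partial_jG_{ii}=\partial_iG_{ij}=0$. Thus $\ell$ is constant in the connected set $U$, and \eqref{e:W} forces $\ell=1$ and $Y=x$.

The conditions $\ell=1$ and $\xi=0$ mean that $p=2Z/|Z|^2$. Therefore
\[
\nabla\sum_i\frac{x_i^2}{s_i(\lambda)}=2Z-|Z|^2p=0 .
\]
The sum tends to $1$ at infinity, so it equals $1$ throughout $U$. Since $\lambda>0$, the set $U$ is disjoint from $E$, that is, $E\subset\widehat K$.

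The function $u$ is then admissible for $\Capa(E)$ and has minimal energy. Hence $u=u_E$. As $u=1$ quasi-everywhere on $\widehat K$ and $u_E<1$ outside $E$, the set $\widehat K\setminus E$ has zero capacity. The converse holds because sets of zero capacity do not affect the potentials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (B) is Proposition \ref{p:main} for the ball of radius $r(K)$, where all the $A_i$ are equal.

For (A), choose coordinates along the axes of $E$. Suppose that $M(K)\le M(E)$ and $\Capa(K)\ge\Capa(E)$, and take $\sigma\ge1$ with $\Capa(\sigma E)=\Capa(K)$. If $A_i$ are the weights of $\sigma E$, then Proposition \ref{p:main} gives
\[
0\le\sum_iA_i\big(M_{ii}(K)-\sigma^NM_{ii}(E)\big)\le(1-\sigma^N)\sum_iA_iM_{ii}(E).
\]
Thus $\sigma=1$, and we are in the equality case of the proposition. This proves both the inequality and the characterization of equality.
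\end{proof}

\begin{rem}\label{r:plates}
Let $K\subset\R^2\times\{0\}\subset\R^3$, so that $M_{33}(K)=0$. Apply \eqref{e:main} to spheroids of capacity $\Capa(K)$ with $a_1=a_2$, and let $a_3\to0$. By \eqref{e:ellM}, $a_1\to\pi r(K)/2$ and $M_{11}(E)/a_1^3\to16/3$. We get
\[
M_{11}(K)+M_{22}(K)\ge\tfrac43\pi^3r(K)^3 .
\]
Thus the disk has the least mean polarization among plates of given capacity.
\end{rem}

\section{Stability for bounded sets}\label{s:bdd}

When $E$ is a ball, the remainder $q$ measures how far $Y$ is from a homothety and how far $u$ is from a radial function. Its weights degenerate near $K$, and nothing is known about the geometry of $K$. We therefore integrate along half-lines, and show that a half-line which stays away from the unit ball and carries a small error cannot approach $K$.

\begin{prop}\label{p:bdd}
Let $R>1$, and let $K\subset B_9$ be compact with $r(K)=1$ and $x_K=0$. Then
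\[
u(x)\ge|x|^{2-N}-C(N,R)\sqrt{D(K)}\qquad\text{for }\ \frac{1+R}2<|x|<R .
\]
\end{prop}

\begin{proof}
We may assume that $K$ is regular. Indeed, the estimate passes to the limit almost everywhere along normalized regular approximations, and it then holds everywhere because $u$ is superharmonic.

Put $\varepsilon=\sqrt{D(K)}$. Fix $1<R_1<R_2<R_3<(1+R)/2$, and let $L=R+10$ and $S=B_{L+1}\setminus\overline B_L$. All constants below depend only on $N$ and $R$.

We use Proposition \ref{p:main} with $E=\overline B_1$. Then $I_i=2/N$, so $\int_Uq=4\omega_N\varepsilon^2$. Set
\[
\rho=u^{-1/(N-2)},\qquad\psi=\frac{|Y|}\rho,\qquad W=Y-x,\qquad G^\circ=G-\frac{\tr G}N\Id .
\]
Here $\rho$ is continuous, with $\rho=1$ on $K$ and $\rho^2=1+\lambda$ in $U$. The function $u$ is an average of the functions $|x-y|^{2-N}$ with $y\in B_9$, so
\[
|x|-9\le\rho\le|x|+9 .
\]
In particular the set $\mathcal G=\{\rho>R_1\}$ contains $\R^N\setminus B_L$.

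The weights $\beta_{ij}$ are bounded below on $\mathcal G$, and the weights $m_i$ are bounded below on $\mathcal G\cap B_{L+1}$. Where $Y\ne0$,
\[
\rho\nabla\psi=(G-\ell\,\Id)^T\frac Y{|Y|}-\frac{|Z|}2\,p^\perp,\qquad
\frac{|Z|^2|p^\perp|^2}4=\sum_{i<j}\xi_{ij}^2,
\]
where $p^\perp$ is the component of $p$ orthogonal to $Y$. It follows from \eqref{e:q} that
\begin{equation}\label{e:errors}
\int_{\mathcal G}|G^\circ|^2+\int_{\mathcal G\cap B_{L+1}}|\nabla\psi|^2\le C\varepsilon^2 .
\end{equation}

We shall use two facts. First, let $\Pi_\theta$ be the orthogonal projection onto $\theta^\perp$. Then $\Pi_\theta\partial_\theta W=\Pi_\theta G^\circ\theta$, and $W$ vanishes at infinity. So, if the half-line $\{y+\tau\theta:\tau\ge0\}$ lies in $U$,
\begin{equation}\label{e:ray}
|\Pi_\theta W(y)|\le\int_0^\infty|G^\circ(y+\tau\theta)|\,d\tau .
\end{equation}
Second, the operator
\[
Tg(x)=\int_{\partial B_1}\int_0^\infty g(x+\tau\theta)\,d\tau\,d\theta=\int_{\R^N}\frac{g(y)}{|x-y|^{N-1}}\,dy
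\]
is bounded from $L^2(\R^N)$ to $L^2(B_{L+1})$, because its kernel belongs to $L^1+L^2$.

\medskip\noindent\textbf{Step 1: the outer shell.}
For $y\in S$, \eqref{e:ray} applies to all $\theta$ with $\theta\cdot y\ge0$, and these half-lines lie in $\mathcal G$. Averaging over $\theta$ gives $|W|\le C\,T(1_{\mathcal G}|G^\circ|)$ in $S$. Thus $\|W\|_{L^2(S)}\le C\varepsilon$.

Let $\psi_0\ge0$ be the mean of $\psi$ on $S$. By Poincar\'e's inequality, $\|\psi-\psi_0\|_{L^2(S)}\le C\varepsilon$. Hence also $\||x|/\rho-\psi_0\|_{L^2(S)}\le C\varepsilon$. The function $(|x|/\rho)^{N-2}=|x|^{N-2}u$ is bounded above and below on $S$, and it has mean $1$ there by Newton's theorem. Therefore $|\psi_0-1|\le C\varepsilon$. Together with \eqref{e:errors}, this shows that
\[
g=1_{\mathcal G}|G^\circ|+1_{\mathcal G\cap B_{L+1}}|\nabla\psi|+1_S|\psi-1|
\quad\text{satisfies}\quad\|g\|_{L^2(\R^N)}\le C\varepsilon .
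\]

\medskip\noindent\textbf{Step 2: propagation along half-lines.}
Let $R_3<|x|<L$. The set of directions $\Theta_x=\{\theta:|\Pi_\theta x|\ge R_2\}$ has measure bounded below. For $\theta\in\Theta_x$ put
\[
\eta(\theta)=\int_0^\infty g(x+\tau\theta)\,d\tau .
\]
Let $y\in\overline B_L$ be a point of this half-line such that the part beyond $y$ lies in $\mathcal G$. That part crosses $S$ in a segment of length at least $1$, so $|\psi(y)-1|\le\eta(\theta)$. By \eqref{e:ray}, $|\Pi_\theta W(y)|\le\eta(\theta)$. Since $\Pi_\theta y=\Pi_\theta x$,
\[
R_2-\eta(\theta)\le|Y(y)|=\psi(y)\rho(y)\le(1+\eta(\theta))\rho(y).
\]
If $\eta(\theta)\le c_0$, for a suitable $c_0>0$, this gives $\rho(y)>R_1$. The half-line then has no last point outside $\mathcal G$, so it lies entirely in $\mathcal G$. We may thus take $y=x$:
\begin{equation}\label{e:good}
\eta(\theta)\le c_0\quad\Longrightarrow\quad x\in\mathcal G,\quad|\Pi_\theta W(x)|+|\psi(x)-1|\le2\eta(\theta).
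\end{equation}

\medskip\noindent\textbf{Step 3: conclusion.}
By Chebyshev's inequality, $\eta\le C\,Tg(x)$ on half of $\Theta_x$ in measure. That half contains two directions spanning lines whose angle is bounded below. If $Tg(x)$ is smaller than a suitable constant, \eqref{e:good} applies to both directions and gives
\[
|W(x)|+|\psi(x)-1|\le C\,Tg(x).
\]
Consequently
\[
\big|u(x)-|x|^{2-N}\big|\le C\,Tg(x).
\]
The last inequality is trivial for the other values of $Tg(x)$, since its left-hand side is at most $1$. Hence the norm of $u-|x|^{2-N}$ in $L^2(B_L\setminus B_{R_3})$ is at most $C\varepsilon$. This function is superharmonic in that annulus, and the mean value inequality gives the pointwise lower bound.
\end{proof}

\section{Reduction to bounded sets}\label{s:red}

A piece of conductor far from the barycenter of the charge adds much more polarization than capacity. Together with Theorem \ref{t:main}, this shows that such pieces can be discarded.

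\begin{lemma}\label{l:red}
Let $r(K)=1$ and $x_K=0$, and put $K'=K\cap\overline B_4$. Then
\[
\Capa(K)-\Capa(K')\le\frac{N^2\omega_N}7\,D(K).
\]
In particular, if $D(K)$ is smaller than a dimensional constant, then
\[
r(K')\ge1-C(N)D(K),\qquad D(K')\le C(N)D(K).
\]
\end{lemma}

\begin{proof}
Let $\eta=\Capa(K)-\Capa(K')$, $u'=h_{K'}[1]$ and $w'=h_{K'}[x]$. By the maximum principle, $|w'|\le4u'$. The components of $w-w'$ belong to $\mathcal H_{K'}$, and so does $|w-w'|$.

The function $u'+\frac14|w-w'|$ is at least $1$ quasi-everywhere on $K$. This is clear on $K'$, and on $K\setminus K'$ we have $|w-w'|\ge|x|-4u'\ge4(1-u')$. Using this function as a competitor for $\Capa(K)$, we get by orthogonality
\[
16\,\eta\le\int|\nabla(w-w')|^2=\tr M(K)-\int|\nabla w'|^2\le\tr M(K)-\tr M(K').
\]
On the other hand, Theorem \ref{t:main}(B) gives
\[
\tr M(K')\ge N^2\omega_N\Big(1-\frac\eta{\kappa_N}\Big)^{\frac N{N-2}}
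\ge N^2\omega_N-\Big(\frac N{N-2}\Big)^2\eta\ge N^2\omega_N-9\eta ,
\]
the first inequality being trivial if $\Capa(K')=0$. Hence $7\eta\le N^2\omega_ND(K)$. The last two assertions follow, because $M(K')\le M(K)$.
\end{proof}

\section{Proof of Theorems \ref{t:stab} and \ref{t:robin}}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:stab}]
For (A), normalize $r(K)=1$ and $x_K=0$, and write $t=R^{2-N}$. Since $\mathcal A\le2$, we may assume that $D(K)$ is small in terms of $N$ and $t$.

Let $K'$ and $u'$ be as in Lemma \ref{l:red}. The set $K'$ has diameter at most $8$, and $x_{K'}$ lies in its convex hull. So $(K'-x_{K'})/r(K')\subset B_9$, and Proposition \ref{p:bdd} applies to this set. Scaling back, we find that $u'>t$ on a sphere of radius at least $R-C\sqrt{D(K)}$. The same inequality holds inside the sphere, by the minimum principle. As $u\ge u'$, the set $\{u>t\}$ contains a ball of radius $R-C\sqrt{D(K)}$.

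The function $\min\{u,t\}/t$ has energy $\Capa(K)/t=\Capa(\overline B_R)$. By the isocapacitary inequality, $|\{u>t\}|\le|B_R|$. The two facts together give $\mathcal A(\{u>t\})\le C\sqrt{D(K)}$.

Part (B) follows from Theorem \ref{t:main}(B) and \eqref{e:dmm}.

To check optimality, let $E_\delta$ have semi-axes $e^\delta,e^{-\delta},1,\dots,1$. By \eqref{e:ellM}, both deficits are smooth even functions of $\delta$ which vanish at $0$. They are therefore $O(\delta^2)$. The set $E_\delta$ and the confocal ellipsoid $\{u_{E_\delta}>t\}$ have asymmetry comparable to $|\delta|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:robin}]
It suffices to prove \eqref{e:suita} at $0\in\Omega$. Write $x^*=x/|x|^2$, and let $K$ be the complement of $\{x^*:x\in\Omega\setminus\{0\}\}$. It is compact, has positive capacity, and satisfies $K=\widehat K$.

By the Kelvin transform, the regular part of the Green function is
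\[
H(x,y)=|x|^{2-N}|y|^{2-N}\,h_K\big[|y^*-\cdot|^{2-N}\big](x^*).
\]
Using \eqref{e:rep}, we obtain for $x,y$ near $0$
\[
H(x,y)=\frac1{\kappa_N}\int_{\R^N}\nabla h_K[\varphi_x]\cdot\nabla h_K[\varphi_y],\qquad
\varphi_y(z)=\big(1-2y\cdot z+|y|^2|z|^2\big)^{\frac{2-N}2}.
\]
At $y=0$ we have $\varphi_y=1$ and $\partial_{y_i}\varphi_y=(N-2)z_i$. Moreover $h_K[z_i]=w_i+(x_K)_iu$.

Put $\tau(x)=H(x,x)$. Since $H$ is symmetric and harmonic in each variable, at the origin
\begin{gather*}
\tau=r(K)^{N-2},\qquad\nabla\tau=2(N-2)\tau\,x_K,\\
\Delta\tau=2\sum_i\partial_{x_i}\partial_{y_i}H=\frac{2(N-2)}{N\omega_N}\tr M(K)+\frac{|\nabla\tau|^2}{2\tau}.
\end{gather*}
For $v=\tau^{1/2}$, Theorem \ref{t:main}(B) now gives
\[
\Delta v=\frac{(N-2)\tr M(K)}{N\omega_Nv}\ge\frac{N(N-2)\,r(K)^N}v=N(N-2)\,v^{\frac{N+2}{N-2}} .
\]
Substituting $v=\varrho^{-(N-2)/2}$ yields \eqref{e:suita}. If equality holds at $0$, then $K$ is a ball up to a set of zero capacity, and inversion gives the stated forms of $\Omega$.

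Finally, $v_\Omega$ is the decreasing limit of the solutions which blow up on the boundaries of a smooth bounded exhaustion of $\Omega$; see \cite{LN}. The subsolution $v$ is bounded on each of these subdomains. By the comparison principle it lies below each of those solutions, and hence below $v_\Omega$.
\end{proof}

\begin{thebibliography}{DMM21}

\bibitem[BF96]{BF}
C.~Bandle and M.~Flucher.
Harmonic radius and concentration of energy; hyperbolic radius and Liouville's equations $\Delta U=e^U$ and $\Delta U=U^{(n+2)/(n-2)}$.
{\em SIAM Rev.}, 38:191--238, 1996.

\bibitem[B\l o13]{Blo}
Z.~B\l ocki.
Suita conjecture and the Ohsawa--Takegoshi extension theorem.
{\em Invent. Math.}, 193:149--158, 2013.

\bibitem[CV03]{CV}
Y.~Capdeboscq and M.~S. Vogelius.
Optimal asymptotic estimates for the volume of internal inhomogeneities in terms of multiple boundary measurements.
{\em M2AN Math. Model. Numer. Anal.}, 37:227--240, 2003.

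\bibitem[DMM21]{DMM}
G.~De~Philippis, M.~Marini, and E.~Mukoseeva.
The sharp quantitative isocapacitary inequality.
{\em Rev. Mat. Iberoam.}, 37:2191--2228, 2021.

\bibitem[GMR26]{GMR}
A.~Guerra, J.~M. Machado, and J.~P.~G. Ramos.
On the effective sharp stability of the Faber--Krahn inequality.
arXiv:2609.07772, 2026.

\bibitem[GNR26]{GNR}
M.~Goldman, M.~Novaga, and B.~Ruffini.
The fractional Faber--Krahn inequality in sharp quantitative form.
arXiv:2610.40232, 2026.

\bibitem[GZ15]{GZ}
Q.~Guan and X.~Zhou.
A solution of an $L^2$ extension problem with an optimal estimate and applications.
{\em Ann. of Math.}, 181:1139--1208, 2015.

\bibitem[Her51]{Her}
J.~G. Herriot.
The polarization of a lens.
{\em Pacific J. Math.}, 1:369--397, 1951.

\bibitem[Kel29]{Kel}
O.~D. Kellogg.
{\em Foundations of Potential Theory}.
Springer, Berlin, 1929.

\bibitem[KM08]{KM}
H.~Kang and G.~W. Milton.
Solutions to the P\'olya--Szeg\H{o} conjecture and the weak Eshelby conjecture.
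{\em Arch. Ration. Mech. Anal.}, 188:93--116, 2008.

\bibitem[LC84]{LC}
K.~A. Lurie and A.~V. Cherkaev.
Exact estimates of conductivity of composites formed by two isotropically conducting media taken in prescribed proportion.
{\em Proc. Roy. Soc. Edinburgh Sect. A}, 99:71--87, 1984.

\bibitem[Lip93]{Lip}
R.~Lipton.
Inequalities for electric and elastic polarization tensors with applications to random composites.
{\em J. Mech. Phys. Solids}, 41:809--833, 1993.

\bibitem[LN74]{LN}
C.~Loewner and L.~Nirenberg.
Partial differential equations invariant under conformal or projective transformations.
In {\em Contributions to Analysis}, pages 245--272. Academic Press, New York, 1974.

\bibitem[PS51]{PS}
G.~P\'olya and G.~Szeg\H{o}.
{\em Isoperimetric Inequalities in Mathematical Physics}.
Princeton University Press, 1951.

\bibitem[Sch57]{Sch}
M.~Schiffer.
Sur la polarisation et la masse virtuelle.
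{\em C. R. Acad. Sci. Paris}, 244:3118--3121, 1957.

\bibitem[SS49]{SS}
M.~Schiffer and G.~Szeg\H{o}.
Virtual mass and polarization.
{\em Trans. Amer. Math. Soc.}, 67:130--205, 1949.

\bibitem[Sui72]{Sui}
N.~Suita.
Capacities and kernels on Riemann surfaces.
{\em Arch. Rational Mech. Anal.}, 46:212--217, 1972.

\bibitem[Tar85]{Tar}
L.~Tartar.
Estimations fines des coefficients homog\'en\'eis\'es.
In {\em Ennio De Giorgi Colloquium}, pages 168--187. Pitman, Boston, 1985.

\bibitem[WL26]{WL}
K.~Wang and J.~Liu.
The sharp quantitative fractional isocapacitary inequality.
arXiv:2612.16692, 2026.

\end{thebibliography}

\end{document}
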